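\documentclass{amsart}

\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\theoremstyle{definition}
\newtheorem{example}{Example}

\title[ML and REML degree of the one-way layout]{A short proof of the
  ML and REML degree formulas for the one-way layout}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
  Likelihood estimates in a random effects model are algebraic
  functions of the data.  Gross, Drton and Petrovi\'c determined their
  degree for the unbalanced one-way layout, both for maximum
  likelihood and for restricted maximum likelihood.  We give a short,
  elementary proof of the two formulas.  Solving the likelihood
  equations for the within-group sum of squares expresses this
  statistic as a rational function of the variance ratio.  The number
  of solutions is then the number of poles of that function, and the
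  poles can be listed by inspection.  The argument also shows that all
  solutions are simple for generic data.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The likelihood of a linear mixed model may have several local maxima.
Its critical equations are rational, so one way to locate the global
maximum is to compute all of their complex solutions.  For generic
data, that is, for data outside a null set, the number of solutions is
constant.  This number is the \emph{maximum likelihood (ML) degree} of
the model \cite{CHKS}.  The corresponding number for restricted
maximum likelihood is the \emph{REML degree}.

This paper concerns the one-way layout with random effects,
\begin{equation}
  \label{eq:model}
  Y_{ij}=\mu+\alpha_i+\varepsilon_{ij},\qquad
  i=1,\dots,q,\quad j=1,\dots,n_i,
\end{equation}
in which $\mu$ is an unknown constant and the variables
$\alpha_i\sim\mathcal N(0,\tau)$ and
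$\varepsilon_{ij}\sim\mathcal N(0,\omega)$ are independent.  Let
$N=n_1+\dots+n_q$.  As in \cite{GDP}, the standing assumptions are
that $q\ge2$ and that some group has more than one observation, so
$N>q$.  We write $\theta=\tau/\omega$ for the variance ratio,
$\bar Y_i$ for the mean of the $i$th group, and
\[
W=\sum_{i=1}^q\sum_{j=1}^{n_i}(Y_{ij}-\bar Y_i)^2
\]
for the within-group sum of squares.  The smallest unbalanced design
already displays our method.

\begin{example}
  \label{ex:small}
  Take two groups of sizes $1$ and $2$, and put
  $\delta=\bar Y_1-\bar Y_2$ and $x=4\theta+3$.  After elimination of
  $\mu$ and $\omega$, the ML and the REML equations can be written as
  \[
  W=\delta^2\,\frac{x^2-3}{x^3}
  \qquad\text{and}\qquad
  W=\frac{2\delta^2}{x},
  \]
  respectively.  The first right-hand side has one triple pole and so
  takes a generic value three times.  The second has one simple pole.
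  Hence the ML degree is three and the REML degree is one.
\end{example}

The general result is the following theorem of Gross, Drton and
Petrovi\'c \cite[Theorem~1]{GDP}.

\begin{theorem}
  \label{thm:main}
  Let $M$ be the number of distinct values among $n_1,\dots,n_q$, and
  let $M_2$ be the number of values that occur at least twice.  Then
  model~\eqref{eq:model} has ML degree $3M+M_2-3$ and REML degree
  $2M+2M_2-3$.  The two degrees agree if $M_2=M$, and otherwise the ML
  degree is the larger one.
\end{theorem}

The proof in \cite{GDP} reduces each system to a rational equation in
$\theta$ with a numerator of degree $4M-3$.  It finds the factors
shared with the denominator by expanding into triple and quadruple
sums.  It then excludes further cancellation by a series of
coprimality arguments, the last of which uses a resultant and the
freedom to vary $W$.  We keep the reduction to $\theta$, but we solve
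for $W$, as in Example~\ref{ex:small}.  No numerator has to be
computed, and the two formulas appear as the pole counts
\[
3(M-1)+M_2 \qquad\text{and}\qquad s+(s-1),\quad s=M-1+M_2.
\]
We also obtain that the solutions are simple, so it does not matter
whether they are counted with multiplicity.

Several other works are close to ours.  Grz\k{a}dziel \cite{Grz} gives
upper bounds for both degrees in general models with two variance
components, using the spectral decomposition of \cite{OSB}.  The way
we eliminate $\omega$ is the one he takes from \cite{GSTU}, and he too
uses the continuous distribution of $W$ to discard special solutions.
For centered Gaussian models with covariance matrix in a pencil, the
ML degree is computed in \cite{CMR} and \cite{FMS} from B\'ezout's
theorem and local intersection multiplicities.  Combined with an
eigenvalue count, \cite[Theorem~4.2]{FMS} gives another route to the
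REML formula, but it does not treat an unknown mean.  The partial
fraction expansion in our Lemma~\ref{lem:R} is, in substance, Rukhin's
representation of the restricted likelihood in meta-analysis
\cite{Rukhin}; we derive it from a residue calculation.  Finally, it
is standard to view an ML degree as the degree of a map to the space
of data \cite{HS}.  Our contribution is the observation that here the
map can be taken to be an explicit function $\theta\mapsto W$ whose
poles are evident.  The proof below relies on none of the cited
results.

Section~\ref{sec:equations} brings the ML and REML equations into a
common form.  The ML degree is computed in Section~\ref{sec:ML} and
the REML degree in Section~\ref{sec:REML}.
Section~\ref{sec:conclusion} contains closing remarks.

\section{Likelihood equations}
\label{sec:equations}

For each group size $n$ that occurs, let $m_n$ be the number of groups
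of that size.  Define the following rational functions of $\theta$:
\[
r=\sum_{i=1}^q\frac{1}{\theta+1/n_i},\qquad
u=\sum_{i=1}^q\frac{\bar Y_i}{\theta+1/n_i},\qquad
v=\sum_{i=1}^q\frac{\bar Y_i^2}{\theta+1/n_i},\qquad
R=v-\frac{u^2}{r}.
\]
None of them involves $W$.  A prime denotes the derivative with
respect to $\theta$.

Throughout, we fix real group means such that
\begin{enumerate}
\item[(G1)] $u$ does not vanish at any zero of $r$, and
\item[(G2)] if $m_n\ge2$, the groups of size $n$ do not all have the
  same mean.
\end{enumerate}
The zeros of $r$ do not depend on the data, and the value of $u$ at
each of them is a nonzero linear form in the means.  So (G1) and (G2)
exclude only finitely many proper subspaces of $\mathbb R^q$.

We will show that the solution counts of Theorem~\ref{thm:main} hold
for all but finitely many values of $W$.  This suffices.  Indeed, the
data consist of the group means and a vector of within-group residuals
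in a space of dimension $N-q\ge1$, and $W$ is the squared length of
that vector.  Finitely many spheres form a null set, so by Fubini's
theorem the exceptional data form a null set.  (The exceptional set is
semialgebraic and hence measurable.)

\subsection{Maximum likelihood}

The covariance matrix of the $i$th group has eigenvalue
$\omega+n_i\tau$ on the all-ones vector and eigenvalue $\omega$ on its
orthogonal complement.  Complex solutions are sought where these
matrices are invertible.  There $\omega\ne0$, so we may use
$(\omega,\theta)$ as coordinates in place of $(\omega,\tau)$.  The
$i$th group contributes
\[
\frac1\omega\bigg[\sum_{j=1}^{n_i}(Y_{ij}-\bar Y_i)^2
+\frac{(\bar Y_i-\mu)^2}{\theta+1/n_i}\bigg]
\]
to the quadratic form in the normal density.  Up to a constant, twice
the log-likelihood is therefore
\begin{equation}
  \label{eq:ell}
  \ell=-N\log\omega-\sum_{i=1}^q\log(1+n_i\theta)
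  -\frac{W+v-2\mu u+\mu^2r}{\omega}.
\end{equation}

\begin{proposition}
  \label{prop:ML}
  The ML equations are equivalent to $\mu=u/r$ together with
  \begin{equation}
    \label{eq:system}
    \nu\,\omega=W+R(\theta),\qquad \omega\,h(\theta)=-R'(\theta),
  \end{equation}
  where $\nu=N$ and $h=r$.  Here $\omega\ne0$, and $\theta$ is neither
  a pole nor a zero of $r$.
\end{proposition}

\begin{proof}
  The equation $\partial\ell/\partial\mu=0$ reads $u=\mu r$.  By (G1),
  it forces $r(\theta)\ne0$ and $\mu=u/r$.  Completing the square
  in~\eqref{eq:ell} gives
  \begin{equation}
    \label{eq:square}
    \ell=-N\log\omega-\sum_{i=1}^q\log(1+n_i\theta)
    -\frac{W+R}{\omega}-\frac{r}{\omega}\Big(\mu-\frac ur\Big)^2.
  \end{equation}
  The partial derivatives of the last term are multiples of $\mu-u/r$.
  The other terms have partial derivatives $-N/\omega+(W+R)/\omega^2$
  in $\omega$ and $-r-R'/\omega$ in $\theta$.
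\end{proof}

\subsection{Restricted maximum likelihood}

The restricted likelihood is the density of the projection of the data
onto the orthogonal complement of the all-ones vector in
$\mathbb R^N$.

\begin{proposition}
  \label{prop:REML}
  The REML equations are the system~\eqref{eq:system} with $\nu=N-1$
  and $h=r+r'/r$, where again $\omega\ne0$.
\end{proposition}

\begin{proof}
  The density of the projection is obtained by integrating the full
  density along the all-ones direction.  Since $\mu$ acts by
  translation in this direction, we may integrate over $\mu$ instead,
  as in \cite{Harville}.  For $\omega>0$ and $\theta\ge0$, the last
  term of~\eqref{eq:square} contributes the factor
  $\sqrt{2\pi\omega/r}$ to $\int e^{\ell/2}\,d\mu$.  Up to a constant,
  twice the restricted log-likelihood is thus
  \[
  -(N-1)\log\omega-\sum_{i=1}^q\log(1+n_i\theta)-\log r
  -\frac{W+R}{\omega}.
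  \]
  Differentiating in $\omega$ and $\theta$ gives~\eqref{eq:system}.
\end{proof}

In both problems, then, we must count the solutions
of~\eqref{eq:system} with $\omega\ne0$ and with $\theta$ outside the
finite set $E$ of zeros and poles of $r$.  Some points of $E$ may be
removable singularities of the REML equations.  Admitting them does
not change the count, because Lemma~\ref{lem:count} below applies to
every finite set $E$ that contains the poles of $R$ and $h$.

\section{Proof of the ML degree formula}
\label{sec:ML}

We first locate the poles of $R$, and then turn the count of solutions
into a count of poles.  Both steps will be reused for REML.

Call a rational function a \emph{positive fraction} if it has the form
\[
f(\theta)=\sum_{k=1}^t\frac{c_k}{\theta-p_k}
\]
with $t\ge1$, distinct real poles $p_k$, and residues $c_k>0$.  For
instance, $r$ is a positive fraction with the $M$ poles $-1/n$ and
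residues $m_n$.  The following fact is classical.

\begin{lemma}
  \label{lem:positive}
  A positive fraction $f$ with $t$ poles has exactly $t-1$ complex
  zeros, all real and simple.  Moreover, $f'<0$ at every real point
  that is not a pole.
\end{lemma}

\begin{proof}
  We have $f'=-\sum_k c_k/(\theta-p_k)^2$.  Between consecutive poles,
  $f$ falls from $+\infty$ to $-\infty$.  This gives $t-1$ distinct
  real zeros, and the numerator of $f$ has degree $t-1$.
\end{proof}

\begin{lemma}
  \label{lem:R}
  The function $R$ is a positive fraction.  Its poles are the $M-1$
  zeros of $r$ and the $M_2$ points $-1/n$ with $m_n\ge2$.
\end{lemma}

\begin{proof}
  The function $R=v-u^2/r$ vanishes at infinity, and it can have poles
  only at the zeros and poles of $r$.  A zero $\zeta$ of $r$ is real
  and simple by Lemma~\ref{lem:positive}.  By (G1), $R$ has a simple
  pole there, with residue
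  \[
  -\frac{u(\zeta)^2}{r'(\zeta)}>0.
  \]
  At $-1/n$, the function $r$ has a simple pole, while $u$ and $v$
  have at most simple poles.  So $R$ has at most a simple pole, with
  residue
  \[
  \sum_{i:\,n_i=n}\bar Y_i^2
  -\frac1{m_n}\bigg(\sum_{i:\,n_i=n}\bar Y_i\bigg)^2 .
  \]
  This is the sum of squared deviations of $m_n$ group means from
  their average.  It is zero if $m_n=1$, and by (G2) it is positive if
  $m_n\ge2$.  Finally, $M-1+M_2\ge1$ because $q\ge2$.
\end{proof}

\begin{lemma}
  \label{lem:count}
  Let $h$ be a positive fraction, let $\nu>0$, and let
  $E\subset\mathbb C$ be a finite set containing the poles of $R$ and
  $h$.  Suppose that
  \[
  \phi=-\nu\,\frac{R'}{h}-R
  \]
  has $D\ge1$ poles in $\mathbb C$, counted with their orders.  Then,
  for all but finitely many $W$, the system~\eqref{eq:system} has
  exactly $D$ solutions with $\omega\ne0$ and $\theta\notin E$, and
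  each of them is simple.
\end{lemma}

\begin{proof}
  A zero $\theta\notin E$ of $h$ is real and has $R'(\theta)<0$, by
  Lemmas~\ref{lem:positive} and~\ref{lem:R}.  It cannot satisfy
  $\omega h=-R'$.  We may therefore divide by $h$,
  and~\eqref{eq:system} becomes
  \begin{equation}
    \label{eq:triangular}
    \omega=-\frac{R'(\theta)}{h(\theta)},\qquad \phi(\theta)=W.
  \end{equation}
  At infinity, $R=O(\theta^{-1})$, $R'=O(\theta^{-2})$ and
  $1/h=O(\theta)$, so $\phi$ tends to zero.  Thus $\phi=P/Q$ in lowest
  terms with $\deg P<\deg Q=D$.  For $W\ne0$, the polynomial $P-WQ$
  has degree $D$ and no root in common with $Q$.  Hence
  $\phi(\theta)=W$ has $D$ roots, counted with multiplicity.

  Let $F$ consist of $E$ and the zeros of $h$, $R'$ and $\phi'$.  This
  set is finite and does not depend on $W$.  If $W\ne0$ is not a value
  of $\phi$ on $F$, then the $D$ roots lie outside $F$.  They are
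  therefore simple, and each yields one simple solution
  of~\eqref{eq:triangular} with $\omega\ne0$ and $\theta\notin E$.
\end{proof}

The poles of $\phi$ lie among the poles of $R$ and the zeros of $h$.
If $p$ is a pole of both $R$ and $h$, with residues $c$ and $b$
respectively, then near $p$ we have
\begin{equation}
  \label{eq:local}
  \phi(\theta)=\Big(\frac{\nu}{b}-1\Big)\frac{c}{\theta-p}+O(1).
\end{equation}
So $\phi$ has a simple pole at $p$ whenever $b<\nu$.

\begin{proof}[Proof of the ML formula in Theorem~\ref{thm:main}]
  Take $\nu=N$ and $h=r$.  By Lemma~\ref{lem:R}, there are two kinds
  of points to examine.
  \begin{itemize}
  \item At each of the $M-1$ zeros of $r$, the function $R'$ has a
    double pole, while $1/r$ and $R$ have simple poles.  So $\phi$ has
    a triple pole.
  \item At each of the $M_2$ points $-1/n$ with $m_n\ge2$,
    formula~\eqref{eq:local} applies with $b=m_n\le q<N$.  So $\phi$
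    has a simple pole.
  \end{itemize}
  By Proposition~\ref{prop:ML} and Lemma~\ref{lem:count}, the ML
  degree is $3(M-1)+M_2$.
\end{proof}

\section{Proof of the REML degree formula}
\label{sec:REML}

Only the choice of $\nu$ and $h$ changes.

\begin{proof}[Proof of the remaining claims in Theorem~\ref{thm:main}]
  Take $\nu=N-1$ and $h=r+r'/r$.  All zeros and poles of $r$ are
  simple, so
  \[
  h=\sum_{n}\frac{m_n-1}{\theta+1/n}
  +\sum_{\zeta:\,r(\zeta)=0}\frac1{\theta-\zeta},
  \]
  where $n$ runs over the distinct group sizes.  Comparing with
  Lemma~\ref{lem:R}, we see that $h$ is a positive fraction with the
  same $s=M-1+M_2$ poles as $R$.  Again there are two kinds of points.
  \begin{itemize}
  \item At each of the $s$ common poles, formula~\eqref{eq:local}
    applies with $b\le q-1<N-1$.  So $\phi$ has a simple pole.
  \item The $s-1$ zeros of $h$ are real and simple by
    Lemma~\ref{lem:positive}.  At each of them $R$ is finite and
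    $R'<0$.  So $\phi$ has a simple pole.
  \end{itemize}
  By Proposition~\ref{prop:REML} and Lemma~\ref{lem:count}, the REML
  degree is $2s-1=2M+2M_2-3$.  The ML degree minus the REML degree is
  $M-M_2\ge0$, which gives the last assertion of the theorem.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

Each degree in Theorem~\ref{thm:main} is the degree of a single
rational map $\theta\mapsto W$.  The two maps differ mainly at the
zeros of $r$, which come from estimating the mean.  These points are
triple poles for ML.  For REML, the term $\log r$ in the restricted
likelihood turns them into simple poles, and $s-1$ new simple poles
appear at the zeros of $h$.

The map $\phi$ also describes the real likelihood surface.  For
$\theta\ge0$, the function obtained by maximizing twice the
(restricted) log-likelihood over the other parameters has derivative
\[
-\frac{\nu R'}{W+R}-h=\frac{h}{W+R}\,(\phi-W),
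\]
and the factor $h/(W+R)$ is positive.  The local maxima with
$\theta>0$ are thus the points where the graph of $\phi$ crosses the
level $W$ from above.  For given group means, one graph therefore
shows which values of $W$ lead to several modes, a phenomenon
illustrated in \cite[Section~7]{GDP}.

\end{document}
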